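\documentclass[a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath, amsfonts, amssymb, amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{sect}[theorem]{}

\numberwithin{equation}{section}

\renewcommand{\AA}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Zbar}{\overline{\ZZ}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\fppf}{\mathrm{fppf}}
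\newcommand{\flf}{\mathrm{flf}}
\newcommand{\et}{\mathrm{et}}
\renewcommand{\setminus}{\smallsetminus}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator*{\colim}{colim}

\title[An effaceability theorem for finite flat covers]{An effaceability theorem for finite flat covers of quasi-projective schemes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that on a scheme with an ample line bundle, every fppf cohomology class of positive degree with coefficients in a finite locally free commutative group scheme vanishes on a finite locally free cover.
It follows that such covers suffice to compute \'etale cohomology with finite locally constant coefficients.
\end{abstract}

\maketitle

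\section{Introduction}

Given a finite flat commutative group scheme $G$ over an excellent noetherian scheme $X$ and an integer $i>0$, Bhatt showed in~\cite[Theorem~1.1]{Bha12} that every class in $H^i_\fppf(X,G)$ lies in the kernel of the pullback
\begin{equation*}
 H^i_\fppf(X,G)\to H^i_\fppf(Y,G)
\end{equation*}
along a suitable finite surjective morphism $Y\to X$.
This leaves open whether $Y\to X$ can be chosen to be \emph{flat}.
Flatness cannot be arranged afterwards:
If $X$ is a smooth complex variety and $Y$ is a normal variety which is not Cohen--Macaulay, then no finite flat $X$-scheme dominates $Y$, since the trace would make $\OO_Y$ a direct summand of a locally free $\OO_X$-module.

\medskip

For $i=1$ there is no difficulty, as a torsor trivializes itself.
For $i=2$ and $G=\boldsymbol{\mu}_n$ the question is tied to Grothendieck's problem whether $\Br(X)=\Br'(X)$, because a cohomological Brauer class which dies on a finite flat cover comes from an Azumaya algebra.
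If $X$ is quasi-projective over a field in which $n$ is invertible, this case has a positive answer by the theorem of Gabber~\cite{dJ} combined with the covering theorem of Kresch and Vistoli~\cite{KV04}.
In higher degrees, Chern classes modulo $n$ can be treated with the covers of Bloch and Gieseker~\cite{BG71}.
For affine $X$ and constant $G$, a positive answer follows from the vanishing theorem for absolutely integrally closed rings (see the chapter on \'etale cohomology in~\cite{Stacks}).
To our knowledge, the general question has remained open for $i\geq 3$, even for smooth complex projective varieties and $G=\ZZ/n$.

\medskip

We answer it for all schemes with an ample line bundle (Theorem~\ref{thm:main}).

\begin{theorem*}
Let $X$ be a quasi-compact scheme with an ample line bundle, $G$ a finite locally free commutative group scheme over $X$ and $i>0$.
For every class $\alpha\in H^i_\fppf(X,G)$ there is a finite locally free surjective morphism $Y\to X$ such that $\alpha$ maps to zero in $H^i_\fppf(Y,G)$.
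\end{theorem*}

Neither the dimension nor the singularities of $X$ are restricted, and the order of $G$ need not be invertible.
The theorem implies that $H^i_\fppf(X,G)$ can be computed in the topology generated by finite locally free covers alone (Theorem~\ref{thm:comparison}).
Gabber's theorem is not used in the proof, and we recover it in Remark~\ref{rem:brauer}.
The covers we construct are non-reduced in general, and we do not decide whether a smooth $X$ admits a smooth $Y$.

\medskip

The proof rests on the following extension result (Theorem~\ref{thm:extension}).

\begin{theorem*}
Let $X$ be a quasi-compact scheme with an ample line bundle and $U\subseteq X$ the non-vanishing locus of a section of an arbitrary line bundle.
Then every finite locally free cover of $U$ is refined by the restriction of a finite locally free cover of $X$.
\end{theorem*}

This statement fails for general open subschemes (Remark~\ref{rem:cone}), so it cannot be fed directly into a Mayer--Vietoris induction over an open covering.
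We get around this by pulling back the cover $(\PP^1)^N\to\PP^N$ to $X$.
The induction can then be carried out along one projection to $\PP^1$ at a time, and each open subscheme which occurs is the complement of finitely many fibres.

Several ingredients have precedents.
The combination of a Mayer--Vietoris argument with a $K$-theoretic normalization of the bundle underlying a cover goes back to the work of Gabber~\cite{Gab81} and Hoobler~\cite{Hoo82} on the Brauer group.
Improving a sheaf by taking the kernel of a general map to a very positive twist is an idea from de Jong's proof~\cite{dJ} of Gabber's theorem.
Pulling back a flat cover of projective space is the device of~\cite{BG71}.

\medskip

Section~\ref{Section:preliminaries} collects a general position lemma and some facts on $K_0$.
In Section~\ref{Section:bundles} we extend vector bundles across a divisor, and in Section~\ref{Section:covers} we do the same for covers.
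Group schemes play no role until Section~\ref{Section:effaceability}, where the main theorem is proved.
Section~\ref{Section:comparison} gives the applications and discusses the hypotheses.

\section{Preliminaries}\label{Section:preliminaries}

A scheme with an ample line bundle is understood to be quasi-compact. It is then separated.
By a \emph{cover} we always mean a finite locally free surjective morphism.
Covers are stable under composition and base change, so finitely many covers of a scheme have a common refinement.
A \emph{vector bundle} is a locally free module of finite, not necessarily constant, rank.
A map of vector bundles is the inclusion of a \emph{subbundle} if it is injective on every fibre, or equivalently, injective with locally free cokernel.

\subsection{Divisorial open subschemes}

\begin{definition}
An open subscheme of a scheme $X$ is called \emph{divisorial} if it is the non-vanishing locus $X_t$ of a global section $t$ of a line bundle $\LL$.
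The section $t$ is allowed to be a zero divisor.
\end{definition}

\begin{sect}\label{para:twists}
Divisorial open subschemes are stable under finite intersections and preimages, and the inclusion $X_t\hookrightarrow X$ is affine.
We always trivialize $\LL$ over $X_t$ by means of $t$.
Hence all twists $F\otimes\LL^k$ of a quasi-coherent module $F$ have the same restriction to $X_t$.
If $X$ is quasi-compact and separated, then
\begin{equation}\label{eqn:localization}
 \colim_k H^q(X,F\otimes\LL^k)\xrightarrow{\ \cong\ } H^q(X_t,F)
\end{equation}
for all $q$, where the transition maps are given by multiplication with $t$.
\end{sect}

\subsection{General position}

Let $\Zbar$ be the ring of all algebraic integers.
We call a scheme \emph{admissible} if it is of finite presentation over $\Zbar$ and has an ample line bundle.
Quasi-compact open subschemes of admissible schemes are admissible.

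\begin{sect}\label{para:skolem}
We use the following special case of Rumely's local-global principle \cite{Rum86,MB89}, which goes back to Skolem.
If $\mathfrak{o}\subseteq\Zbar$ is the ring of integers of a number field and $W\subseteq\AA^e_{\mathfrak{o}}$ is an open subscheme which surjects onto $\Spec(\mathfrak{o})$, then the $\mathfrak{o}$-scheme $W$ has a $\Zbar$-valued point.
\end{sect}

\begin{lemma}\label{lemma:generalposition}
For every admissible scheme $X$ there is an integer $n\geq 1$ with the following property.
Let $B$ be a vector bundle on $X$ generated by global sections $b_1,\dots,b_e$, and let $r\geq 1$ be an integer with $|r-\rk_x(B)|\geq n$ for all $x\in X$.
Then there are $r$ linear combinations of $b_1,\dots,b_e$ with coefficients in $\Zbar$ such that the resulting map $\OO_X^r\to B$ has maximal rank on every fibre.
\end{lemma}
\begin{proof}
Choose $n\geq 1$ larger than the dimension of every fibre of $X\to\Spec(\Zbar)$.
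The scheme $X$, the bundle $B$ and its generating sections descend to a scheme $X_0$ of finite type over the ring of integers $\mathfrak{o}$ of a number field.
We have $\dim(X_0)\leq n$.

The affine space $\AA^{er}_{\mathfrak{o}}$ parametrizes $r$-tuples of linear combinations of the $b_j$.
Let $Z\subseteq X_0\times_{\mathfrak{o}}\AA^{er}_{\mathfrak{o}}$ be the closed subset where the universal map $\OO^r\to B$ does not have maximal rank.
For $x\in X_0$, the linear map $k(x)^{er}\to\Hom(k(x)^r,B\otimes k(x))$ is surjective.
Therefore the fibre $Z_x$ is empty or of codimension $|r-\rk_x(B)|+1\geq n+1$, and we get $\dim(Z)\leq er-1$.
A dominant morphism of schemes of finite type over $\ZZ$ does not increase the dimension.
So the closure of the image of $Z$ in $\AA^{er}_{\mathfrak{o}}$ has dimension at most $er-1$ and contains no fibre of $\AA^{er}_{\mathfrak{o}}\to\Spec(\mathfrak{o})$.
By~\ref{para:skolem} its complement has a $\Zbar$-valued point, which provides the coefficients.
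\end{proof}

\subsection{The Grothendieck group}

\begin{sect}\label{para:K0}
Let $X$ be admissible and $K_0(X)$ the Grothendieck ring of vector bundles on $X$.
We need two known facts.
\begin{enumerate}
 \item Every element of $K_0(X)$ of rank zero is nilpotent.
 After descending to a scheme of finite type over $\ZZ$, this is contained in~\cite[V, Corollary~3.10]{FL85}.
 \item Let $U\subseteq X$ be a quasi-compact open subscheme and $F$ a vector bundle on $U$ whose class lies in the image of $K_0(X)\to K_0(U)$.
 Then there is a bounded complex $P^\bullet$ of vector bundles on $X$ such that $P^\bullet|_U$ is isomorphic to $F$ in the derived category.
 This is due to Thomason and Trobaugh~\cite[5.2.2(a) and 2.3.1(d)]{TT90}.
\end{enumerate}
\end{sect}

\begin{lemma}\label{lemma:effective}
Let $X$ be admissible and $\gamma\in K_0(X)$ a class of constant positive rank.
Then some positive multiple of $\gamma$ is the class of a vector bundle.
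\end{lemma}
\begin{proof}
Let $C\subseteq K_0(X)\otimes\QQ$ be the set of non-negative rational multiples of classes of vector bundles.
It is closed under sums and products, and it suffices to show that $\gamma\in C$.

Let $\HH$ be an ample line bundle.
Any vector bundle $B$ is a quotient of a bundle $Q=(\HH^{-m})^{\oplus r}$ with $\HH^m$ globally generated, and such a $Q$ is a subbundle of some $\OO_X^N$.
Thus
\[
 N-[B]=[\ker(Q\to B)]+[\OO_X^N/Q]\in C.
\]
It follows that for every $y\in K_0(X)\otimes\QQ$ we have $N\pm y\in C$ for all large $N$.
Hence $1+\varepsilon y\in C$ for all $\varepsilon\in\QQ$ sufficiently close to zero.
By averaging, the same holds for $1+\sum_j\varepsilon_jy_j$ for any fixed finite family $(y_j)$.

Now write $\gamma=\rk(\gamma)(1+x)$, where $x$ is nilpotent by~\ref{para:K0}(1).
The coefficients of the finite sum
\[
 u_m:=1+\sum_{j\geq 1}\binom{1/m}{j}x^j
\]
tend to zero for $j\geq 1$ and $m\to\infty$.
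So $u_m\in C$ for large $m$, and $\gamma=\rk(\gamma)\,u_m^m\in C$.
\end{proof}

For affine schemes, the next statement is a well-known theorem of Bass.

\begin{corollary}\label{cor:tensorinverse}
Let $X$ be admissible and $E$ a vector bundle of constant positive rank on $X$.
Then there is a vector bundle $B$ such that $E\oplus (E\otimes B)$ has the same class in $K_0(X)$ as a trivial bundle.
\end{corollary}
\begin{proof}
By~\ref{para:K0}(1), the class $[E]$ is invertible in $K_0(X)\otimes\QQ$.
So there is a class $\gamma\in K_0(X)$ of constant rank at least $2$ such that $[E]\gamma$ is a positive integer.
Lemma~\ref{lemma:effective} gives an integer $N\geq 1$ and a vector bundle $B'$ with $[B']=N(\gamma-1)$.
For $B:=B'\oplus\OO_X^{N-1}$ we have $1+[B]=N\gamma$.
\end{proof}

\section{Extending vector bundles}\label{Section:bundles}

\begin{sect}\label{para:situation}
In this section, $X$ is an admissible scheme, $t$ is a global section of a line bundle $\LL$ and $U=X_t$.
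We say that a vector bundle $F$ on $U$ \emph{extends} if it is isomorphic to the restriction of a vector bundle on $X$.
It \emph{extends stably} if $F\oplus\OO_U^M$ extends for some $M$.
If a bundle of constant rank extends, then it has an extension of constant rank, since the locus where a given extension has a different rank is open, closed and disjoint from $U$.
\end{sect}

The important point in the following proposition is that $M$ does not depend on $J$.
This will allow us to apply it repeatedly to its own output.

\begin{proposition}\label{prop:monad}
Let $P_1$ and $P_0$ be vector bundles on $X$ and $d\colon P_1|_U\to P_0|_U$ the inclusion of a subbundle.
Then there is an integer $M\geq 1$ such that for every vector bundle $J$ on $X$ of constant rank at least $M$ and every map $w\colon P_1|_U\to J|_U$, the cokernel of
\[
 (d,w)\colon P_1|_U\to P_0|_U\oplus J|_U
\]
extends.
\end{proposition}
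\begin{proof}
After twisting $P_1$ by a negative power of $\LL$, we may assume by~\eqref{eqn:localization} that $d$ is defined on all of $X$.
Choose an ample line bundle $\HH$ with global sections $s_0,\dots,s_N$ such that the $X_{s_j}$ are affine and cover $X$.

\smallskip
\emph{Step 1: The choice of $M$.}
By a \emph{pair of type $(m,k)$} we mean a pair of maps
\[
 v\colon P_1\to\HH^m,\qquad \varphi\colon P_0\to\HH^m\otimes\LL^k\qquad\text{with}\qquad \varphi\circ d=t^kv.
\]
The pairs of a given type form a $\Zbar$-module.
We claim that there are integers $k,m_0\geq 0$ such that for all $m\geq m_0$, the bundle $P_1^\vee\otimes\HH^m$ is generated by the first components of finitely many pairs of type $(m,k)$.

Let $v$ be a section of $P_1^\vee$ over $X_{s_j}$.
Since $X_{s_j}\cap U$ is affine, $d$ has a retraction there, and so $v$ factors through $d$ over $X_{s_j}\cap U$.
By~\eqref{eqn:localization} for the section $t$, for all large $k$ there is a map $\varphi\colon P_0\to\LL^k$ over $X_{s_j}$ with $\varphi\circ d=t^kv$.
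By~\eqref{eqn:localization} for the section $s_j$, the pair $(s_j^mv,s_j^m\varphi)$ extends to a pair of type $(m,k)$ on $X$ for all large $m$.
Applying this to a finite generating set of $P_1^\vee$ over each $X_{s_j}$ proves the claim.

Let $n$ be the integer of Lemma~\ref{lemma:generalposition} and $\rho$ an upper bound for the rank of $P_1$.
We set $r:=\rho+n$ and $M:=r+n$.

\smallskip
\emph{Step 2: The construction of the extension.}
Let $J$ and $w$ be given.
After twisting $J$ by a large power of $\LL$, we may assume that $w=t^{k+1}w_0$ for a map $w_0\colon P_1\to J\otimes\LL^{-k-1}$ defined on $X$.
Next, choose $m\geq m_0$ such that $J^\vee\otimes\LL^k\otimes\HH^m$ is globally generated, and set $Q:=(\HH^m)^{\oplus r}$.

We apply Lemma~\ref{lemma:generalposition} twice.
Applied to $P_1^\vee\otimes\HH^m$ and the generators from Step~1, it yields the inclusion of a subbundle $v\colon P_1\to Q$ together with a map $\varphi\colon P_0\to Q\otimes\LL^k$ such that $\varphi\circ d=t^kv$.
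Applied to $J^\vee\otimes\LL^k\otimes\HH^m$, whose rank is at least $r+n$, it yields a surjection $\psi\colon J\to Q\otimes\LL^k$.
Denote the twists of $\psi$ by the same letter and put
\[
 v':=v+t\,(\psi\circ w_0)\colon P_1\to Q.
\]
Consider the maps
\begin{equation}\label{eqn:monad}
 P_1\xrightarrow{\ a=(d,\,w,\,v')\ }P_0\oplus J\oplus Q\xrightarrow{\ b=(\varphi,\,\psi,\,-t^k)\ }Q\otimes\LL^k .
\end{equation}
We have $b\circ a=t^kv+t^{k+1}\psi\circ w_0-t^kv'=0$.
The map $b$ is surjective because $\psi$ is.
The map $a$ is injective on every fibre:
At a point of $U$ this holds for $d$, and at a point outside $U$ it holds for $v'$, which agrees with $v$ on that fibre.
Thus~\eqref{eqn:monad} is a monad in the sense of Horrocks, and $\ker(b)/\im(a)$ is a vector bundle on $X$.

Over $U$ the component $-t^k$ of $b$ is invertible.
Hence the projection $\ker(b)\to P_0\oplus J$ is an isomorphism over $U$.
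It carries $a$ to $(d,w)$, so $\ker(b)/\im(a)$ is the desired extension.
\end{proof}

\begin{corollary}\label{cor:stableextension}
A vector bundle $F$ on $U$ whose class lies in the image of $K_0(X)\to K_0(U)$ extends stably.
\end{corollary}
\begin{proof}
Suppose that a bundle $B$ on $U$ and a subbundle $B'\subseteq B$ both extend stably.
Choose $M_0$ such that $B'\oplus\OO_U^{M_0}$ and $B\oplus\OO_U^{M_0}$ extend.
Proposition~\ref{prop:monad} with $J=\OO_X^M$ and $w=0$ shows that $B/B'$ extends stably.
By duality, the kernel of a surjection between two bundles which extend stably extends stably as well.

Let $P^\bullet$ be as in~\ref{para:K0}(2), and let $Z^q$ and $B^q$ be the sheaves of cycles and boundaries of $P^\bullet|_U$.
We have exact sequences
\[
\begin{array}{ll}
 0\to Z^q\to P^q|_U\to Z^{q+1}\to 0 & \text{for } q\geq 0,\\[2pt]
 0\to B^0\to Z^0\to F\to 0, & \\[2pt]
 0\to B^q\to P^q|_U\to B^{q+1}\to 0 & \text{for } q<0.
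\end{array}
\]
By descending induction on $q$, all their terms are vector bundles.
By the first paragraph, descending induction shows that $Z^0$ extends stably, and ascending induction shows that $B^0$ does.
Hence so does $F=Z^0/B^0$.
\end{proof}

\section{Extending covers}\label{Section:covers}

To extend an algebra structure, we let it degenerate to a square-zero extension along the zero locus of $t$.
This degeneration is standard in the study of finite algebras, see for instance~\cite{HJNTY}.

\begin{construction}\label{construction:order}
Let $t$ be a global section of a line bundle $\LL$ on a scheme $X$, and let
\[
 0\to\OO_X\xrightarrow{1}A\to F\to 0
\]
be an exact sequence of vector bundles.
Denote by $A'$ its pullback along $t\colon F\otimes\LL^{-1}\to F$.
The projection $A'\to A$ is an isomorphism over $X_t$.
The map
\[
 \OO_X\oplus (A\otimes\LL^{-1})\to A',\qquad (c,b)\mapsto (c+tb,\bar b)
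\]
is surjective, and its kernel consists of the elements $(-t\lambda,1\otimes\lambda)$ with $\lambda\in\LL^{-1}$.

Suppose that $A$ is a commutative algebra with unit $1$.
Then the rule
\[
 (c,b)(c',b')=(cc',\,cb'+c'b+tbb')
\]
makes $\OO_X\oplus (A\otimes\LL^{-1})$ a commutative algebra in which the above kernel is an ideal.
So $A'$ inherits an algebra structure, and $A'\to A$ is a homomorphism.

Locally, trivialize $\LL$ and choose a basis $1,e_1,\dots,e_r$ of $A$ with
\[
 e_ie_j=c_{ij}+\sum_l c_{ij}^le_l.
\]
Then $1$ and the images of the $(0,e_i)$ form a basis of $A'$ with structure constants $t^2c_{ij}$ and $tc_{ij}^l$.
\end{construction}

\begin{lemma}\label{lemma:algebra}
In the situation of~\ref{para:situation}, let $\Spec(E)\to U$ be a cover.
If the vector bundle $E/\OO_U$ extends, then this cover is the restriction of a cover of $X$.
\end{lemma}
\begin{proof}
Let $F$ be an extension of $E/\OO_U$.
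The sequence $0\to\OO_U\to E\to F|_U\to 0$ defines a class in $H^1(U,F^\vee)$.
By~\eqref{eqn:localization}, after twisting $F$ by a negative power of $\LL$, it is the restriction of an exact sequence $0\to\OO_X\to A_0\to F\to 0$.
Define $A_{k+1}:=A_k'$ as in Construction~\ref{construction:order}.
All the $A_k$ restrict to the vector bundle $E$ on $U$.

For an open $W\subseteq X$, let $\Mult_k(W)$ be the set of commutative algebra structures on $A_k|_W$ with unit $1$.
This is a sheaf in $W$, and Construction~\ref{construction:order} provides maps $\Mult_k\to\Mult_{k+1}$ which are bijective over $U$.
We claim that restriction gives a bijection
\begin{equation}\label{eqn:mult}
 \colim_k\Mult_k(W)\to\Mult_0(W\cap U)
\end{equation}
for $W=X$.

First let $W=\Spec(R)$ be affine with $F|_W$ and $\LL|_W$ free.
Then $\Mult_k(W)$ is the set of families $(c_{ij},c_{ij}^l)$ in $R$ which satisfy the equations for commutativity and associativity.
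Give $c_{ij}$ weight $2$ and $c_{ij}^l$ weight $1$.
The equations are finite in number and homogeneous of positive weight, and the transition maps multiply a quantity of weight $e$ by $t^e$.
So after sufficiently many transitions, a solution in $R[1/t]$ comes from a family in $R$, and after further transitions this family is a solution.
Likewise, two solutions in $R$ which agree in $R[1/t]$ eventually become equal.
Thus~\eqref{eqn:mult} is bijective for such $W$.

The scheme $X$ is covered by finitely many such $W$, and their intersections are of the same kind.
As filtered colimits commute with finite limits, the claim follows.
Hence the multiplication of $E$ extends to some $A_k$.
Since $A_k$ has positive rank everywhere, $\Spec(A_k)\to X$ is a cover.
\end{proof}

\begin{theorem}\label{thm:extension}
Let $X$ be a scheme with an ample line bundle, $U\subseteq X$ a divisorial open subscheme and $D\to U$ a cover.
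Then there is a cover $Y\to X$ such that $Y\times_XU\to U$ factors through $D$.
\end{theorem}
\begin{proof}
By noetherian approximation~\cite[C.8 and C.9]{TT90}, the scheme $X$, the section defining $U$ and the cover $D$ arise by base change from the same data on a scheme of finite type over $\ZZ$ with an ample line bundle.
So we may assume that $X$ is of finite type over $\ZZ$.
A solution of the problem for $X\otimes\Zbar$ descends to $X\otimes\mathfrak{o}$ for the ring of integers $\mathfrak{o}$ of some number field, and $X\otimes\mathfrak{o}\to X$ is a cover.
Therefore we may assume instead that $X$ is admissible.

We are free to replace $D$ by any cover of $U$ which maps to $D$.
Taking disjoint unions of copies of $D$ over the loci where its degree is constant, we can assume that $D=\Spec(E)$ has constant degree.
Let $B$ be a bundle on $U$ as in Corollary~\ref{cor:tensorinverse}, and replace $E$ by the $E$-algebra $E\oplus(E\otimes B)$ in which the second summand has square zero.
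Now $E$ has the class of a trivial bundle.
By Corollary~\ref{cor:stableextension}, there are an integer $M_0$ and a vector bundle $P_0$ on $X$ with $P_0|_U=E\oplus\OO_U^{M_0}$.

Put $P_1:=\OO_X\oplus\OO_X^{M_0}$, and let $d\colon P_1|_U\to P_0|_U$ be the direct sum of the unit of $E$ and the identity.
This is the inclusion of a subbundle.
Let $M$ be the corresponding integer from Proposition~\ref{prop:monad}.
Applying the proposition to maps of the form $w=(\sigma,0)$, we obtain:
\begin{itemize}
 \item[$(\ast)$] If a bundle $J$ on $U$ of constant rank at least $M$ extends and $\sigma\in\Gamma(U,J)$, then $(E\oplus J)/\OO_U\cdot(1,\sigma)$ extends.
\end{itemize}

Consider the bundles $J_j:=E^{\oplus j}\oplus\OO_U^{M-j}$ for $0\leq j\leq M$.
They all have constant rank at least $M$, and $J_0$ extends.
If $j<M$ and $\sigma$ is the generator of the last summand $\OO_U$ of $J_j$, then
\[
 (E\oplus J_j)/\OO_U\cdot(1,\sigma)\cong J_{j+1}.
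\]
So by $(\ast)$ and induction, $J_M=E^{\oplus M}$ extends.
We apply $(\ast)$ once more, with $J=E^{\oplus M}$ and $\sigma=(1,\dots,1)$.
It shows that the quotient of the product algebra $E^{M+1}$ by its unit extends.
By Lemma~\ref{lemma:algebra}, there is a cover of $X$ whose restriction to $U$ is the disjoint union of $M+1$ copies of $\Spec(E)$.
\end{proof}

\begin{remark}\label{rem:cone}
Theorem~\ref{thm:extension} does not hold for arbitrary open subschemes.
Let $X=\AA^2_\CC/\{\pm1\}$, let $j\colon U\hookrightarrow X$ be the complement of the vertex, and let $D=\AA^2_\CC\setminus\{0\}$.
Then $D=\Spec(\OO_U\oplus L)$ for a line bundle $L$ which becomes trivial on $D$.
Suppose that a cover $f\colon Y\to X$ factors through $D$ over $U$.
By flat base change, $f^*j_*L\cong f^*j_*\OO_U=\OO_Y$.
Then $j_*L$ is locally free by faithfully flat descent, which is false at the vertex.
\end{remark}

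\section{Effaceability}\label{Section:effaceability}

\begin{sect}\label{para:cohomology}
Let $X$ be a scheme with an ample line bundle and $G$ a finite locally free commutative group scheme over $X$.
For an $X$-scheme $Y$ we write $H^i(Y):=H^i_\fppf(Y,G)$.
Besides the Mayer--Vietoris sequence for two open subschemes, we use two properties of these groups.
\begin{enumerate}
 \item A class in $H^1(Y)$ is represented by a $G$-torsor. This torsor is a cover of $Y$ on which the class vanishes.
 \item For $i\geq 2$, a class in $H^i(Y)$ vanishes \'etale-locally on $Y$.
 Indeed, there is a resolution $0\to G\to G_0\to G_1\to 0$ by smooth commutative group schemes~\cite[Proposition~2.2.1]{Beg80}.
 By~\cite[Th\'eor\`eme~11.7]{Gro68}, $H^i(Y)$ is therefore the \'etale hypercohomology of a complex concentrated in degrees $0$ and $1$.
\end{enumerate}
\end{sect}

\begin{definition}
A class $\alpha\in H^i(Y)$ is called \emph{effaceable} if it vanishes on some cover of $Y$.
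\end{definition}

A class which becomes effaceable on a cover is itself effaceable.
Note also that covers and quasi-compact open subschemes of $X$ again have an ample line bundle.

\begin{lemma}\label{lemma:zariski}
Let $i\geq 2$ and $\alpha\in H^i(X)$.
Then there is a cover $Y\to X$ such that $\alpha$ vanishes Zariski-locally on $Y$.
\end{lemma}
\begin{proof}
The affine divisorial open subschemes form a basis of the topology of $X$.
By~\ref{para:cohomology}(2) and the local structure of \'etale morphisms, every point of $X$ has such a neighbourhood $U=\Spec(R)$ with a surjective standard \'etale morphism
\[
 W=\Spec\bigl((R[T]/f)[1/g]\bigr)\to U
\]
such that $\alpha|_W=0$. Here $f$ is monic.
Let $D\to U$ be the cover given by the universal splitting algebra of $f$, over which $f=\prod_j(T-\theta_j)$.
As $W\to U$ is surjective, the open subschemes $\{g(\theta_j)\neq 0\}$ cover $D$.
Each of them maps to $W$ over $U$, so $\alpha$ vanishes Zariski-locally on $D$.

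By Theorem~\ref{thm:extension}, there is a cover of $X$ which factors through $D$ over $U$.
Finitely many such $U$ cover $X$, and we take for $Y$ a common refinement of the corresponding covers.
\end{proof}

\begin{sect}\label{para:induction}
In the next two statements we fix $i\geq 2$ and assume the following \emph{induction hypothesis}:
On every $X$-scheme $Y$ with an ample line bundle, all classes in $H^{i-1}(Y)$ are effaceable.
\end{sect}

\begin{lemma}\label{lemma:gluing}
Assume~\ref{para:induction}, and let $X=U\cup V$ with $U$ and $V$ divisorial.
If the restrictions of $\alpha\in H^i(X)$ to $U$ and to $V$ are effaceable, then so is $\alpha$.
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:extension}, we may replace $X$ by a cover and assume that $\alpha$ vanishes on $U$ and on $V$.
Then $\alpha=\partial\beta$ for a class $\beta\in H^{i-1}(U\cap V)$, where $\partial$ is the boundary map of the Mayer--Vietoris sequence.
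By the induction hypothesis, $\beta$ is effaceable.
Since $U\cap V$ is divisorial, Theorem~\ref{thm:extension} gives a cover $Y\to X$ such that $\beta$ vanishes on $Y\times_X(U\cap V)$.
As $\partial$ commutes with pullback, $\alpha$ vanishes on $Y$.
\end{proof}

\begin{corollary}\label{cor:line}
Assume~\ref{para:induction}.
Let $X$ be a scheme over a ring $R$ and $h\colon X\to\PP^1_R$ an $R$-morphism.
Let $a_0,\dots,a_N\subseteq\PP^1_R$ be pairwise disjoint sections, and set
\[
 W_j:=\PP^1_R\setminus\bigcup_{l\neq j}a_l.
\]
If $\alpha\in H^i(X)$ is effaceable on every $h^{-1}(W_j)$, then $\alpha$ is effaceable.
\end{corollary}
\begin{proof}
As the sections are disjoint, $W_0\cup\dots\cup W_j$ is the complement of $\bigcup_{l>j}a_l$.
Let $X_j$ be its preimage under $h$.
Then $X_j$ and $h^{-1}(W_j)$ are divisorial in $X$, and hence in every open subscheme containing them.
We have $X_0=h^{-1}(W_0)$, $X_N=X$ and $X_j=X_{j-1}\cup h^{-1}(W_j)$.
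The assertion follows from Lemma~\ref{lemma:gluing} by induction on $j$.
\end{proof}

\begin{construction}\label{construction:lines}
Let $s_0,\dots,s_N$ with $N\geq 1$ be global sections of a line bundle on $X$ without common zero.
Choose a prime $p>N$ and a primitive $p$-th root of unity $\zeta$, and set $R:=\ZZ[\zeta]$.
The elements
\[
 a_j:=\frac{\zeta^j-1}{\zeta-1}\in R\qquad (0\leq j\leq N)
\]
have invertible pairwise differences, so they define pairwise disjoint sections of $\PP^1_R$.
On $X_R$ consider the binary form
\[
 f(T,S):=\sum_{j=0}^Ns_j\prod_{l\neq j}(T-a_lS)
\]
of degree $N$.
Its value $f(a_j,1)$ is a unit multiple of $s_j$.
In particular, $f$ is non-zero at every point and defines a morphism from $X_R$ to the projective space $\PP^N_R$ of binary forms of degree $N$.

Multiplication of linear forms gives a morphism $(\PP^1_R)^N\to\PP^N_R$, where a linear form is identified with its zero.
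It is finite and surjective between smooth $R$-schemes of the same relative dimension, hence a cover.
Therefore
\[
 X':=X_R\times_{\PP^N_R}(\PP^1_R)^N\to X
\]
is a cover.
It comes with morphisms $h_1,\dots,h_N\colon X'\to\PP^1_R$ whose values at a point are the zeros of $f$ there.
Consequently,
\begin{equation}\label{eqn:productopens}
 X'_{s_j}=\bigcap_{k=1}^Nh_k^{-1}(\PP^1_R\setminus a_j).
\end{equation}
\end{construction}

\begin{theorem}\label{thm:main}
Let $X$ be a scheme with an ample line bundle, $G$ a finite locally free commutative group scheme over $X$ and $i>0$.
Then every class $\alpha\in H^i_\fppf(X,G)$ vanishes on a finite locally free cover of $X$.
\end{theorem}
\begin{proof}
We argue by induction on $i$, for all $X$ and $G$ at once.
The case $i=1$ is~\ref{para:cohomology}(1).
Let $i\geq 2$, so that~\ref{para:induction} is available.

By Lemma~\ref{lemma:zariski}, we may assume that $\alpha$ vanishes Zariski-locally.
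Then there are sections $s_0,\dots,s_N$ of a power of an ample line bundle, with $N\geq 1$ and without common zero, such that $\alpha$ vanishes on every $X_{s_j}$.
Let $X'\to X$ be the cover of Construction~\ref{construction:lines}, and let $W_j\subseteq\PP^1_R$ be as in Corollary~\ref{cor:line}.
For $0\leq k\leq N$ and $j_1,\dots,j_k\in\{0,\dots,N\}$, put
\[
 X'(j_1,\dots,j_k):=h_1^{-1}(W_{j_1})\cap\dots\cap h_k^{-1}(W_{j_k}).
\]
These are quasi-compact open subschemes of $X'$.
We show by descending induction on $k$ that $\alpha$ is effaceable on each of them.

Let $k=N$.
Among the $N+1$ indices there is one, say $j$, which differs from all of $j_1,\dots,j_N$.
Then none of $W_{j_1},\dots,W_{j_N}$ meets $a_j$.
By~\eqref{eqn:productopens} we have $X'(j_1,\dots,j_N)\subseteq X'_{s_j}$, and so $\alpha$ vanishes there.

Let $k<N$, and restrict $h_{k+1}$ to $X'(j_1,\dots,j_k)$.
The preimage of $W_j$ is $X'(j_1,\dots,j_k,j)$, on which $\alpha$ is already known to be effaceable.
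By Corollary~\ref{cor:line}, $\alpha$ is effaceable on $X'(j_1,\dots,j_k)$.

For $k=0$ we conclude that $\alpha$ is effaceable on $X'$, and hence on $X$.
\end{proof}

\section{A comparison theorem for the finite flat topology}\label{Section:comparison}

\begin{sect}
For a scheme $X$, let $X_\flf$ be the category of finite $X$-schemes of finite presentation.
We endow it with the topology whose coverings are the finite jointly surjective families of finite locally free morphisms.
In particular, Zariski coverings are not coverings of this site in general.
The inclusion into the big fppf site preserves finite limits and coverings, so it defines a morphism of sites $\varepsilon\colon X_\fppf\to X_\flf$.
\end{sect}

\begin{theorem}\label{thm:comparison}
Let $X$ be a scheme with an ample line bundle and $G$ a finite locally free commutative group scheme over $X$.
Then the canonical map
\[
 H^i(X_\flf,G)\to H^i_\fppf(X,G)
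\]
is an isomorphism for all $i$.
If $G$ is \'etale, both groups agree with $H^i_\et(X,G)$.
\end{theorem}
\begin{proof}
The sheaf $R^q\varepsilon_*G$ is associated with the presheaf $Y\mapsto H^q_\fppf(Y,G)$ on $X_\flf$.
Every object of $X_\flf$ has an ample line bundle, so this sheaf is zero for $q>0$ by Theorem~\ref{thm:main}.
The first assertion follows from the Leray spectral sequence, and the second from~\cite[Th\'eor\`eme~11.7]{Gro68}.
\end{proof}

Over the complex numbers, Theorem~\ref{thm:main} takes the following form.

\begin{corollary}\label{cor:betti}
Let $X$ be a quasi-projective complex variety and $n\geq 1$.
Then there is a finite flat surjective morphism $f\colon Y\to X$ such that
\[
 f^*H^i(X(\CC),\ZZ/n)=0\qquad\text{and}\qquad f^*H^i(X(\CC),\ZZ)\subseteq n\,H^i(Y(\CC),\ZZ)
\]
for all $i>0$.
If $X$ is smooth, then $Y$ is Cohen--Macaulay.
\end{corollary}
\begin{proof}
The group $\bigoplus_{i>0}H^i(X(\CC),\ZZ/n)$ is finite and agrees with \'etale cohomology.
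So one cover kills all its elements.
The statement on integral classes follows from the Bockstein sequence.
A finite flat scheme over a Cohen--Macaulay scheme is Cohen--Macaulay.
\end{proof}

\begin{corollary}\label{cor:semiabelian}
Let $X$ be a scheme with an ample line bundle and $A$ a torus or an abelian scheme over $X$.
Then every torsion class in $H^i_\et(X,A)$ with $i>0$ vanishes on a cover of $X$.
\end{corollary}
\begin{proof}
As $A$ is smooth, we may use fppf cohomology.
Multiplication by $n$ on $A$ is an epimorphism with finite locally free kernel $A[n]$.
So a class killed by $n$ comes from $H^i_\fppf(X,A[n])$, and Theorem~\ref{thm:main} applies.
\end{proof}

\begin{remark}\label{rem:brauer}
A class in $H^2_\et(X,\GG_m)$ which vanishes on a cover is the class of an Azumaya algebra, see~\cite{Gab81} or~\cite{Hoo82}.
Hence the case $A=\GG_m$ and $i=2$ of Corollary~\ref{cor:semiabelian} gives Gabber's theorem that $\Br(X)=\Br'(X)$ for schemes with an ample line bundle.
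For the same reason, some hypothesis on $X$ is needed in Theorem~\ref{thm:main}:
Edidin, Hassett, Kresch and Vistoli~\cite{EHKV01} found a non-separated normal surface with $\Br(X)\neq\Br'(X)$.
\end{remark}

\begin{remark}
In Theorem~\ref{thm:main}, one cannot replace $G$ by an arbitrary constructible \'etale sheaf.
Let $j\colon\AA^1_\CC\setminus\{0,1\}\hookrightarrow\AA^1_\CC$ and $n\geq 2$.
Let $\alpha\in H^1_\et(\AA^1_\CC,j_!\ZZ/n)$ be the boundary of the function on $\{0,1\}$ with values $0$ and $1$.
If $\alpha$ vanished on a cover $Y$, this function would extend to a locally constant function on $Y$.
This is impossible, since every connected component of $Y$ surjects onto $\AA^1_\CC$.
\end{remark}

\end{document}
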